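\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title[The optimal singular value condition in Nehari's theorem]{The optimal
singular value condition in Nehari's theorem on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$ and $m=\lfloor d/2\rfloor$. We show that a Hankel form on
$H^2(\D^d)$ has a bounded symbol as soon as its singular values are
$O((\log\log n)^{-m/2})$, and that no slower decay is sufficient. The dual
statement is an optimal weak factorization theorem valid for all functions in
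$H^1(\D^d)$. We also show that the best constant in Nehari's estimate for the
Schatten class $S_p$ lies between $(c\log p)^{m/2}$ and $(C\log p)^{m/2}$,
where $c$ and $C$ depend neither on $p$ nor on $d$.
\end{abstract}

\maketitle

This paper answers the following question: How fast must the singular values of
a Hankel form on the $d$-dimensional polydisc decay if the form is to have a
bounded symbol? It was recently shown in \cite{BaP,LW} that decay like a
negative power of $n$ is enough. We find the exact threshold in every
dimension; it is a power of $\log\log n$. The method also determines how the
constants depend on $d$, a problem first studied by J.~Ortega-Cerd\`a and
K.~Seip \cite{OS} in response to a question of H.~Helson \cite{H2}.

We begin with notation and the present state of Nehari's problem. Write $\D$
for the unit disc and $\T$ for its boundary. Integrals over $\T^d$, the norms
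$\|\cdot\|_p$, and the inner product $\langle\cdot,\cdot\rangle$ refer to Haar
probability measure, and $P_+$ projects $L^2(\T^d)$ orthogonally onto the Hardy
space $H^2(\D^d)$. A function $\psi$ in $H^2(\D^d)$ gives rise to the Hankel
form $H_\psi(f,g)=\langle fg,\psi\rangle$, defined initially for analytic
polynomials. We identify the form with its matrix in the basis of monomials.
The singular value $s_n(H_\psi)$ is the distance in operator norm from this
matrix to the matrices of rank less than $n$, and $\|H_\psi\|_{S_p}$ is the
$\ell^p$ norm of the singular values. A \emph{bounded symbol} for $H_\psi$ is a
function $\varphi$ in $L^\infty(\T^d)$ with $P_+\varphi=\psi$. By the
Hahn--Banach theorem, the least norm of such a function is
\[
\|\psi\|_*=\sup\{|\langle f,\psi\rangle|:\ f \text{ an analytic polynomial},\
\|f\|_1\le1\}.
\]
Z.~Nehari \cite{Ne} proved that $\|\psi\|_*=\|H_\psi\|$ when $d=1$. The
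estimate $\|\psi\|_*\le C_d\|H_\psi\|$ was asserted for $d=2$ in \cite{FL} and
for $d>2$ in \cite{LT}, but I.~Holmes, S.~Treil, and A.~Volberg \cite{HTV}
found a gap in the argument. A bounded symbol is known to exist when $H_\psi$
is in $S_2$, by a theorem of Helson \cite{H1}, and more generally when $H_\psi$
is in $S_p$ for some $p<\infty$, by theorems of K.~Bampouras and K.-M.~Perfekt
\cite{BaP} for $d=2$ and C.~Li and K.~Wang \cite{LW} for all $d$. (The last two
papers use products of half-planes, which is equivalent via the Cayley
transform.) Throughout the paper, we set
\[
m=\lfloor d/2\rfloor\qquad\text{and}\qquad \ell(x)=\log\log(x+15),
\]
so that $\ell(x)>1$ for $x\ge1$.

\begin{theorem}\label{sv}
Let $d\ge2$, and let $(\sigma_n)$ be a nonincreasing sequence of positive
numbers. The following statements are equivalent.
\begin{itemize}
\item[(a)] Every Hankel form on $H^2(\D^d)$ with $s_n(H_\psi)\le\sigma_n$ for
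all $n$ has a bounded symbol.
\item[(b)] Every $f$ in $H^1(\D^d)$ has a locally uniformly convergent
expansion $f=\sum_n\lambda_ng_nh_n$, where $(g_n)$ and $(h_n)$ are orthonormal
sequences in $H^2(\D^d)$, $\lambda_1\ge\lambda_2\ge\cdots\ge0$, and
$\sum_n\sigma_n\lambda_n<\infty$.
\item[(c)] $\sigma_n=O\big((\log\log n)^{-m/2}\big)$.
\end{itemize}
Moreover, there is a constant $K_d$ such that
\begin{equation}\label{main}
\|\psi\|_*\le K_d\,\sup_{n\ge1}\ \ell(n)^{m/2}s_n(H_\psi).
\end{equation}
\end{theorem}

When $\sigma_n\equiv1$, statement (a) is the unrestricted form of Nehari's
theorem, and (b) is the usual weak factorization of $H^1(\D^d)$. Since (c) then
fails, the assertion of \cite{FL,LT} cannot be upheld. The main point of
Theorem~\ref{sv} is the positive result \eqref{main} that takes its place. Note
that the threshold is attained, and that it is the same in dimension $2m+1$ as
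in dimension $2m$.

Our second theorem concerns the least constant $C_{d,p}$ such that
$\|\psi\|_*\le C_{d,p}\|H_\psi\|_{S_p}$ on $\D^d$. Helson's theorem says that
$C_{d,2}=1$. Building on \cite{OS}, O.~F.~Brevig and Perfekt \cite{BrP} showed
that $C_{d,p}\to\infty$ as $d\to\infty$ when $p>5.738\ldots$, and Bampouras
\cite{Ba} extended this to $p>4$. The proof in \cite{LW} that $C_{d,p}$ is
finite passes through a packing constant of order $p^d$.

\begin{theorem}\label{sp}
There are absolute constants $c,C>0$ such that
\[
(c\log p)^{m/2}\le C_{d,p}\le(C\log p)^{m/2}
\]
for all $d\ge2$ and $2\le p<\infty$.
\end{theorem}

The two constants considered in \cite{OS} can now be estimated from both sides,
once the degree is restricted. Let $\|f\|_{1,w}$ be the infimum of
$\sum_j\|g_j\|_2\|h_j\|_2$ over all representations $f=\sum_jg_jh_j$ with
$g_j,h_j$ in $H^2(\D^d)$. Let $C_d(N)$ and $A_d(N)$ be the suprema of
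$\|\psi\|_*/\|H_\psi\|$ and $\|f\|_{1,w}/\|f\|_1$, respectively, over nonzero
polynomials of degree at most $N$ in each variable. It is shown in \cite{OS}
that $C_d(1)\ge(\pi^2/8)^{d/4}$ for even $d$.

\begin{corollary}
There are absolute constants $c,C>0$ such that $C_d(N)$ and $A_d(N)$ lie
between $(c\,\ell(N))^{m/2}$ and $(C\ell(N))^{m/2}$ for all $d\ge2$ and
$N\ge1$.
\end{corollary}

We prove the upper bounds first. They rest on three lemmas that compare a
Carleson condition on rectangles with the corresponding condition on open sets,
and on two standard lemmas that link these conditions to Hankel forms. We then
construct examples showing that the bounds are sharp. The letters $c$ and $C$
denote positive absolute constants whose values may change. Since $d\le3m$, a
factor $C^d$ can always be absorbed in a factor $C^m$.

\medskip

For $k\ge0$, divide $\T$ in the usual way into $2^k$ half-open dyadic arcs of
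measure $2^{-k}$, said to be of generation $k$. A \emph{rectangle} is a product
$R=R_1\times\cdots\times R_d$ of dyadic arcs, and $k(R)=(k_1(R),\dots,k_d(R))$
lists the generations of its sides. A \emph{mass} is a nonnegative function
$\mu$ on the set of rectangles. We put
\[
|\mu|=\sum_R\mu(R),\qquad \mu^*(Q)=\frac1{|Q|}\sum_{R\subset Q}\mu(R),\qquad
\kappa(\mu)=\sup_Q\mu^*(Q),\qquad F_\mu=\sum_R\mu(R)\frac{1_R}{|R|}.
\]
If $R$ and $R'$ meet, then the smallest rectangle $R\vee R'$ containing both
satisfies $|R\cap R'|\,|R\vee R'|=|R|\,|R'|$. Hence
\begin{equation}\label{energy}
E(\mu,\nu):=\int_{\T^d}F_\mu F_\nu
=\sum_{R\cap R'\ne\emptyset}\frac{\mu(R)\nu(R')}{|R\vee R'|}.
\end{equation}
We write $E(\mu)=E(\mu,\mu)$. Our aim is to verify S.-Y.~A.~Chang's condition
\cite{Ch}, which reads
\begin{equation}\label{chang}
\sum_{R\subset\Omega}\mu(R)\le K|\Omega|\quad
\text{for every union $\Omega$ of rectangles.}
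\end{equation}
This condition holds if $E(\nu)\le K|\nu|$ for every finitely supported mass
$\nu\le\mu$. Indeed, if $\nu$ is carried by rectangles in $\Omega$, then
$|\nu|^2=(\int_\Omega F_\nu)^2\le|\Omega|E(\nu)$.

The first lemma explains the exponent $m$: of two intersecting rectangles, one
has the shorter side in at least half of the coordinates.

\begin{lemma}\label{scales}
Suppose that, for each $i$, the $i$th sides of the rectangles in the support of
$\mu$ belong to at most $n_i$ generations, and set $n=n_1\cdots n_d$. Then, for
$q\ge2$,
\[
E(\mu)\le C^dq^mn^{2/q}\kappa(\mu)|\mu|.
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa(\mu)\le1$. Write $F=F_\mu$. Given
$S\subset\{1,\dots,d\}$, let $l=(l_i)_{i\notin S}$ range over the vectors in
which each $l_i$ is one of the generations occurring in coordinate $i$. Let
$G_l$ be the part of $F$ coming from rectangles with $k_i(R)=l_i$ for all
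$i\notin S$, and let $Z_l=\sum_{l'\ge l}G_{l'}$, the order being
coordinatewise. Let $W_l$ be obtained by averaging $Z_l$, in the variables
outside $S$, over the rectangles $J$ of generation $l$. On $\T^S\times J$ we
have $W_l=F_{\mu_J}$, where $\mu_J$ is the mass in dimension $|S|$ given by
\[
\mu_J(R')=\frac1{|J|}\sum_{J'\subset J}\mu(R'\times J').
\]
Clearly $\kappa(\mu_J)\le1$, and $\sum_J|J|\,|\mu_J|\le|\mu|$ for each $l$.

We first show that, in every dimension $d\ge0$,
\begin{equation}\label{moment}
\int F^q\le q^{dq}n|\mu|.
\end{equation}
This is trivial for $d=0$, when $\mu$ is a number in $[0,1]$. If it is known in
dimension $|S|$, then we may apply it to each $\mu_J$ to get
\begin{equation}\label{maxW}
\int\max_lW_l^q\le\sum_l\int W_l^q\le q^{|S|q}n|\mu|.
\end{equation}
For the inductive step, take $S=\{1,\dots,d-1\}$ and use the following argument
of A.~Garsia \cite{Ga}. With $A_l=\sum_{l'\le l}G_{l'}$, we have
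\[
F^q\le q\sum_lG_lA_l^{q-1}=q\sum_l\big(A_l^{q-1}-(A_l-G_l)^{q-1}\big)Z_l.
\]
As functions of the last variable, $A_l$ and $G_l$ are constant on arcs of
generation $l$. We may therefore replace $Z_l$ by $W_l$ when we integrate, so
that $\int F^q\le q\int F^{q-1}\max_lW_l$. By H\"older's inequality,
$\|F\|_q\le q\|\max_lW_l\|_q$, and \eqref{moment} follows from \eqref{maxW}.
Thus \eqref{maxW} holds for every $S$.

Given two rectangles, we can label them $R$ and $R'$ so that
$k_i(R')\ge k_i(R)$ for at least $d-m$ values of $i$. Hence
$F^2\le2\sum_{|S|=m}\sum_lG_lZ_l$. Since $\int G_lZ_l=\int G_lW_l$, we infer
from \eqref{maxW} that
\[
E(\mu)\le2\sum_{|S|=m}\int F\max_lW_l\le2^{d+1}\|F\|_{q'}\,q^m(n|\mu|)^{1/q},
\]
where $q'=q/(q-1)$. H\"older's inequality gives
$\|F\|_{q'}\le|\mu|^{1-2/q}E(\mu)^{1/q}$, whence
\[
E(\mu)\le\big(2^{d+1}q^mn^{1/q}\big)^{q'}|\mu|.
\]
It remains to note that $q'\le2$ and $q^{q'}\le eq$.
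\end{proof}

We next remove the restriction on the number of generations.

\begin{lemma}\label{lp}
Let $\mu$ be finitely supported, let $p\ge2$, and let $\beta$ be the $\ell^p$
norm of the numbers $\mu(R)/|R|$. Then
\[
E(\mu)\le(C\log p)^m(\kappa(\mu)+\beta)|\mu|.
\]
In particular, if the support of $\mu$ consists of at most $r$ rectangles, then
\begin{equation}\label{count}
E(\mu)\le(C\ell(r))^m\kappa(\mu)|\mu|.
\end{equation}
\end{lemma}

\begin{proof}
Set $L=\lceil4p\log_2(13p)\rceil$. We split the sum \eqref{energy} according to
the size of $j=k(R)-k(R')$, writing $|j|=\sum_i|j_i|$.

Consider first the pairs with $|j|>dL$. At the cost of a factor $2$, we may
assume that $|R|\le|R'|$. Then $t=\sum_i\max(j_i,0)$ is at least $|j|/2$. For
fixed $R'$ and $j$, at most $2^t$ rectangles $R$ meet $R'$, and each of them
satisfies $|R\vee R'|=2^t|R|$. By H\"older's inequality, the sum of
$\mu(R)/|R\vee R'|$ over all the rectangles $R$ in question is at most
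$\beta X^{1/p'}$, where
\[
X=\sum_{|j|>dL}2^{-|j|/(2p)}
\le\Big(2^{-L/(4p)}\sum_{i\in\Z}2^{-|i|/(4p)}\Big)^d
\le\big(2^{-L/(4p)}\,13p\big)^d\le1.
\]
These pairs therefore contribute at most $2\beta|\mu|$.

If $|j|\le dL$, then there are positive integers $a_1,\dots,a_d$ with
$\sum_ia_i\le2d$ and $|j_i|<a_iL$ for all $i$. There are at most $4^d$ such
vectors $a$, and we fix one of them. Tile $\Z^d$ by boxes $\Sigma$ with side
lengths $a_iL$, and let $\mu_\Sigma$ be the restriction of $\mu$ to the
rectangles with $k(R)$ in $\Sigma$. The vectors $k(R)$ and $k(R')$ lie in equal
or adjacent boxes. By the Cauchy--Schwarz inequality, the pairs associated with
$a$ contribute at most $3^d\sum_\Sigma E(\mu_\Sigma)$. Lemma~\ref{scales}
applies to $\mu_\Sigma$ with $n=\prod_ia_iL\le(2L)^d$. Choosing $q=\log(2L)$,
we get $E(\mu_\Sigma)\le(C\log p)^m\kappa(\mu)|\mu_\Sigma|$, and we sum over
$\Sigma$ and $a$.

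To obtain \eqref{count}, take $p=\log(r+15)$, so that $\beta\le e\kappa(\mu)$.
\end{proof}

The third lemma is what allows us to reach the endpoint in Theorem~\ref{sv}. It
shows that infinitely many masses, each of them critical for \eqref{count}, can
be added without loss.

\begin{lemma}\label{endpoint}
Let $\mu$ be finitely supported with $\kappa(\mu)\le1$, and let $B\ge1$.
Suppose that, for every $t\ge1$, at most $\exp\exp(Bt)$ rectangles $Q$ satisfy
$\mu^*(Q)>t^{-m}$. Then $E(\mu)\le K|\mu|$, where $K$ depends only on $d$ and
$B$.
\end{lemma}

\begin{proof}
The constants implied by $\lesssim$ may depend on $d$ and $B$. For $j\ge0$, let
$\cI_j$ be the set of arcs that occur as a side of some $Q$ with
$\mu^*(Q)>2^{-jm}$. These sets increase with $j$, and $\cI_0$ is empty. For
$j\ge1$, let $\mu_j$ be the restriction of $\mu$ to the rectangles that have
all their sides in $\cI_j$ and at least one side outside $\cI_{j-1}$. Then
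$\mu=\sum_j\mu_j$, and $\mu_j$ is supported on at most
$r_j=(d\exp\exp(B2^j))^d$ rectangles. We claim that
\begin{equation}\label{kj}
\kappa(\mu_j)\le d\,2^{-(j-1)m}.
\end{equation}
To see this, fix $Q$ and $i$, and consider the maximal dyadic arcs
$I\subset Q_i$ that are not in $\cI_{j-1}$. Let $Q^I$ be $Q$ with its $i$th
side replaced by $I$. The rectangles $Q^I$ are disjoint, and
$\mu^*(Q^I)\le2^{-(j-1)m}$ by the definition of $\cI_{j-1}$. Every $R\subset Q$
with $R_i\notin\cI_{j-1}$ lies in one of them. Summing over $I$ and $i$, we get
\eqref{kj}. Since $\ell(r_j)\lesssim2^j$, it follows from \eqref{count} that
$E(\mu_j)\lesssim|\mu_j|$.

Now let $j\le l$. We estimate $E(\mu_j,\mu_l)$ by viewing $\mu_l$ at the
resolution of $\mu_j$. Let $\cJ$ consist of $\T$ and all dyadic arcs that
contain some $I$ in $\cI_j$ and have measure at most $r_j|I|$. Given a
rectangle $R'$, form $\widetilde{R}'$ by replacing each side with the smallest
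arc of $\cJ$ containing it. Let $\nu$ be the image of $\mu_l$ under the map
$R'\mapsto\widetilde R'$. Then $|\nu|=|\mu_l|$ and
$\kappa(\nu)\le\kappa(\mu_l)$, because $R'\subset\widetilde R'$. Also, $\nu$ is
supported on at most $(\#\cJ)^d$ rectangles, and
$\#\cJ\le1+(1+\log_2r_j)\#\cI_j$. Hence \eqref{count} and \eqref{kj} give
\[
E(\nu)\lesssim2^{-(l-j)m}|\mu_l|.
\]
Suppose that $R$ is in the support of $\mu_j$, that $R$ meets $R'$, and that
$|R\vee R'|\le r_j|R|$. Then all sides of $R\vee R'$ are in $\cJ$, so that
$\widetilde R'\subset R\vee R'$ and $R\vee\widetilde R'=R\vee R'$. Such pairs
thus contribute at most $E(\mu_j,\nu)$ to $E(\mu_j,\mu_l)$. The remaining pairs
contribute at most
\[
\frac1{r_j}\sum_R\frac{\mu_j(R)}{|R|}\,|\mu_l|\le\kappa(\mu_j)|\mu_l|.
\]
Applying the Cauchy--Schwarz inequality to $E(\mu_j,\nu)$, we conclude that
\[
E(\mu_j,\mu_l)\lesssim2^{-(l-j)m/2}|\mu_j|^{1/2}|\mu_l|^{1/2}+2^{-jm}|\mu_l|.
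\]
The sum of the right-hand side over $j\le l$ is $\lesssim|\mu|$.
\end{proof}

We now attach a mass to each analytic function. Let $dA$ be normalized area
measure on $\D$, and set
\[
\cD f=\partial_1\cdots\partial_d(z_1\cdots z_df),\qquad
d\tau=\prod_{i=1}^d\log\frac1{|z_i|^2}\,dA(z_i).
\]
A computation with monomials shows that $\cD$ is an isometry from $H^2(\D^d)$
into $L^2(\tau)$. The sets
$\Delta(I)=\{\rho\zeta:\ \zeta\in I,\ 1-|I|\le\rho<1-|I|/2\}$ partition $\D$ as
$I$ ranges over the dyadic arcs. We define
\[
\mu_f(R)=\int_{\Delta(R_1)\times\cdots\times\Delta(R_d)}|\cD f|^2\,d\tau,
\]
and we note that
\begin{equation}\label{pairing}
|\langle f,\psi\rangle|\le\sum_R\big(\mu_f(R)\mu_\psi(R)\big)^{1/2}.
\end{equation}
The next lemma is one half of the duality theorem of Chang and R.~Fefferman
\cite{CF}. We include the proof to keep track of the dimension.

\begin{lemma}\label{duality}
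If $\mu$ satisfies \eqref{chang} and $f$ is an analytic polynomial, then
\[
\sum_R\big(\mu_f(R)\mu(R)\big)^{1/2}\le C^dK^{1/2}\|f\|_1.
\]
In particular, $\|\psi\|_*\le C^dK^{1/2}$ if $\mu_\psi$ satisfies
\eqref{chang}.
\end{lemma}

\begin{proof}
Put $G=F_{\mu_f}^{1/2}$. When $d=1$, the function $G$ is dominated by a constant
times the sum of $\|f\|_1$ and the Lusin area integral of $zf$. The area
integral maps $H^1(\D)$ boundedly into $L^1(\T)$ \cite{MZ}, so
$\|G\|_1\le C\|f\|_1$. Here $G(\zeta)$ is the norm of an element of $L^2(\tau)$
that depends linearly on $f$. By the Khintchine--Kahane inequality, the estimate
therefore extends to functions $f$ with values in a Hilbert space. Applying it
in one variable at a time, we obtain $\|G\|_1\le C^d\|f\|_1$ in dimension $d$.

For $j$ in $\Z$, let $\Omega_j=\{G>2^j\}$, and let $\cR_j$ consist of the
rectangles with $|R\cap\Omega_j|>|R|/2\ge|R\cap\Omega_{j+1}|$. Each $R$ with
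$\mu_f(R)>0$ belongs to exactly one $\cR_j$. The dyadic strong maximal operator
has norm at most $2^d$ on $L^2$, so the union $U_j$ of the rectangles in
$\cR_j$ has measure at most $4^{d+1}|\Omega_j|$. Moreover,
\[
\sum_{R\in\cR_j}\mu_f(R)\le2\int_{U_j\setminus\Omega_{j+1}}G^2
\le2^{2j+3}|U_j|,\qquad \sum_{R\in\cR_j}\mu(R)\le K|U_j|.
\]
By the Cauchy--Schwarz inequality, the sum to be estimated is at most
$C^dK^{1/2}\sum_j2^j|\Omega_j|\le 2C^dK^{1/2}\|G\|_1$. The last assertion
follows from \eqref{pairing}.
\end{proof}

Let $\zeta_I$ be the midpoint of the arc $I$, and put $a_I=(1-|I|)\zeta_I$, so
that $a_\T=0$. For a rectangle $Q$, let $e_Q$ be the normalized Szeg\H{o}
kernel at the point $(a_{Q_1},\dots,a_{Q_d})$. When $H_\psi$ is bounded, we let
$\Gamma$ be the operator on $H^2(\D^d)$ having the same matrix, so that
$\|\Gamma f\|_2=\|P_+(\overline f\psi)\|_2$ for bounded analytic $f$. The first
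estimate below is the familiar fact that Hankel forms control rectangular BMO;
cf.\ \cite{FS}.

\begin{lemma}\label{kernels}
We have $\mu_\psi^*(Q)\le C^d\|\Gamma e_Q\|_2^2$ for every $Q$, and
$\sum_Q|\langle e_Q,v\rangle|^4\le C^d\|v\|_2^4$ for every $v$ in $H^2(\D^d)$.
\end{lemma}

\begin{proof}
Set $\gamma_a(z)=\log|(1-\overline az)/(z-a)|^2$. In one variable, with $a=a_I$
and $\Psi=z\psi$, we have
$P_+(\overline{e_I}\psi)=(1-|a|^2)^{1/2}(\Psi-\Psi(a))/(z-a)$. By Green's
formula, the square of its norm is $\int|\Psi'|^2\gamma_a\,dA$. Polarizing and
taking tensor products, we find that
\[
\|P_+(\overline{e_Q}\psi)\|_2^2
=\int_{\D^d}|\cD\psi|^2\prod_{i=1}^d\gamma_{a_{Q_i}}(z_i)\,dA(z_i)
\]
for polynomials $\psi$. For general $\psi$, Fatou's lemma gives the inequality
$\ge$. Since $\gamma_a(z)\ge(1-|a|^2)(1-|z|^2)|1-\overline az|^{-2}$, we have
$\gamma_0\le C|I|\gamma_{a_I}$ on $\bigcup_{J\subset I}\Delta(J)$; this is
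trivial for $I=\T$. The first estimate follows.

The discs with center $a_I$ and radius $|I|/10$ are disjoint and lie in $\D$.
By the sub-mean value property,
\[
\sum_Q|\langle e_Q,v\rangle|^4\le C^d\int_{\D^d}|v|^4\prod_idA(z_i)
=C^d\sum_\alpha\frac{|\widehat{v^2}(\alpha)|^2}{\prod_i(\alpha_i+1)}.
\]
The coefficient $\widehat{v^2}(\alpha)$ is a sum of $\prod_i(\alpha_i+1)$
products of coefficients of $v$. The last sum is thus at most $\|v\|_2^4$, by
the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of the upper bounds]
In both theorems $\Gamma$ is compact, so there is an orthonormal sequence
$(v_n)$ such that $\|\Gamma f\|_2^2=\sum_ns_n^2|\langle f,v_n\rangle|^2$, where
$s_n=s_n(H_\psi)$.

To prove \eqref{main}, assume that $s_n\le\ell(n)^{-m/2}$ for all $n$. Given
$t\ge1$, set $r=\lceil\exp\exp(2t)\rceil$, so that $s_r^2\le t^{-m}/2$. If
$\|\Gamma e_Q\|_2^2>t^{-m}$, then
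$\sum_{n<r}|\langle e_Q,v_n\rangle|^2>t^{-m}/2$. On the other hand,
Lemma~\ref{kernels} and Minkowski's inequality give
\[
\sum_Q\Big(\sum_{n<r}|\langle e_Q,v_n\rangle|^2\Big)^2\le C^dr^2.
\]
The number of such $Q$ is therefore at most $4t^{2m}C^dr^2\le\exp\exp(Bt)$,
with $B$ depending only on $d$. By the first part of Lemma~\ref{kernels}, every
finitely supported mass $\nu\le C^{-d}\mu_\psi$ satisfies the hypotheses of
Lemma~\ref{endpoint}. Hence $\mu_\psi$ satisfies \eqref{chang} with a constant
depending only on $d$, and Lemma~\ref{duality} yields \eqref{main}. In
particular, (c) implies (a).

Next assume that $\|H_\psi\|_{S_p}\le1$. By Jensen's inequality,
$\|\Gamma e_Q\|_2^p\le\sum_ns_n^p|\langle e_Q,v_n\rangle|^2$. Taking $\ell^2$
norms with respect to $Q$ and using Lemma~\ref{kernels}, we get
$\sum_Q\|\Gamma e_Q\|_2^{2p}\le C^d$. Thus the $\ell^p$ norm of $\mu_\psi^*$ is
at most $C^d$. This norm dominates both $\kappa(\nu)$ and the number $\beta$ of
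Lemma~\ref{lp} for every $\nu\le\mu_\psi$. So $\mu_\psi$ satisfies
\eqref{chang} with $K=(C\log p)^m$, and Lemma~\ref{duality} gives the upper
bound in Theorem~\ref{sp}.

If $\psi$ has degree at most $N$ in each variable, then $H_\psi$ has rank at
most $(N+1)^d$. With $p=2+\log N$, we get $\|H_\psi\|_{S_p}\le e^d\|H_\psi\|$
and hence $C_d(N)\le(C\ell(N))^{m/2}$. By duality, $\|f\|_{1,w}$ is the
supremum of $|\langle f,\psi\rangle|$ over all $\psi$ with $\|H_\psi\|\le1$. If
$f$ has degree at most $N$ in each variable, then we may replace $\psi$ by a de
la Vall\'ee Poussin mean of degree at most $2N$. Rotations of $\psi$ preserve
$\|H_\psi\|$, so this norm grows by a factor of at most $3^d$. Therefore
$A_d(N)\le3^dC_d(2N)$.
\end{proof}

\begin{proof}[Proof that \textup{(c)} implies \textup{(b)}]
We may take $\sigma_n=\ell(n)^{-m/2}$. The matrices $T=(t_{\alpha\beta})$,
indexed by $\N_0^d\times\N_0^d$, for which
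$\|T\|_\sigma=\sum_n\sigma_ns_n(T)$ is finite form a Banach space of compact
operators \cite[Ch.~III]{GK}. Put
$\pi T=\sum t_{\alpha\beta}z^{\alpha+\beta}$. For an analytic polynomial $f$,
let $\|f\|_\sigma$ be the infimum of $\|T\|_\sigma$ over all finitely supported
$T$ with $\pi T=f$.

Fix such an $f$. The Hahn--Banach theorem gives a linear functional $\Lambda$
on the polynomials with $\Lambda f=\|f\|_\sigma$ and
$|\Lambda(\pi T)|\le\|T\|_\sigma$ for all finitely supported $T$. Let $A'$ be a
finite section of the matrix $A=(\Lambda z^{\alpha+\beta})$. Choosing for $T$ a
suitable partial isometry of rank at most $n$, we see that
\[
ns_n(A')\le s_1(A')+\cdots+s_n(A')\le\sigma_1+\cdots+\sigma_n\le K_d'n\sigma_n.
\]
Thus $A$ is bounded, and $s_n(A)\le K_d'\sigma_n$ by the min-max principle.
Consequently $\Lambda=\langle\cdot,\psi\rangle$ for some $\psi$ with
$H_\psi=A$, and \eqref{main} shows that $\|f\|_\sigma\le K_dK_d'\|f\|_1$.

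A general $f$ in $H^1(\D^d)$ is the sum of a series of polynomials whose norms
are summable. Hence $f=\pi T$ for some $T$ with $\|T\|_\sigma<\infty$. The
Schmidt expansion
$t_{\alpha\beta}=\sum_n\lambda_n\widehat g_n(\alpha)\widehat h_n(\beta)$ now
gives (b). The series converges locally uniformly because, by Bessel's
inequality, its tail from the $n$th term on is at most
$\lambda_n\prod_i(1-|z_i|^2)^{-1}$.
\end{proof}

We turn to the examples, for which the following statement is all we need.

\begin{lemma}\label{example}
For all integers $d\ge2$ and $N\ge1$, there is a nonzero analytic polynomial
$\psi$, of degree less than $N$ in each variable, such that
\[
\|H_\psi\|\le1\qquad\text{and}\qquad
\|\psi\|_2^2\ge(c\,\ell(N))^{m/2}\|\psi\|_1.
\]
\end{lemma}

The recursion in the proof is modeled on L.~Carleson's counterexample
\cite{Ca}, in the form given by T.~Tao \cite{Ta}, where two compressed copies of
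a configuration are each cut down to half of the square. We cut along a
function of $z\overline w$ instead. This amounts to multiplying by a
homogeneous polynomial, and it keeps the Hankel norm bounded. The passage from
two to $d$ variables is by products, as in \cite{OS}.

\begin{proof}[Proof of Lemma~\ref{example}]
It suffices to find, for each $k\ge1$, a polynomial $\psi$ in two variables, of
degree less than $\exp\exp(3k)$ in each of them, such that
\begin{equation}\label{three}
\|H_\psi\|\le12,\qquad\|\psi\|_2^2\ge1/2,\qquad\|\psi\|_1\le2/\sqrt k.
\end{equation}
Indeed, if $N\ge\exp\exp3$, then we take $k=\lfloor(\log\log N)/3\rfloor$ and
use $12^{-m}\prod_{i=1}^m\psi(z_{2i-1},z_{2i})$, whose Hankel matrix is a
tensor product. For smaller $N$ we use the constant $1$.

Fix $k$, and set $D=16k^2$ and $M=2D+2$. Let $u$ be the Fej\'er mean of degree
$D$ of the indicator function of a half circle. Then $0\le u\le1$,
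$\int u=1/2$, and $|\widehat u(n)|\le1/\pi$ for $n\ne0$. By Parseval's formula,
\begin{equation}\label{u2}
\frac12-\int u^2\le\sum_{n\ne0}\frac{\min(1,2|n|/D)}{\pi^2n^2}
\le\frac1{\sqrt D}=\frac1{4k}.
\end{equation}
The Fej\'er--Riesz theorem provides a homogeneous analytic polynomial $\Phi$ of
degree $D$ with $|\Phi(z,w)|^2=u(z\overline w)$ on $\T^2$. Since $2D<M$, we
have
\begin{equation}\label{indep}
\int u(z\overline w)^i\,h(z^M,w^M)=\int u^i\int h,\qquad i=1,2,
\end{equation}
for every continuous function $h$ on $\T^2$. For an analytic polynomial $\psi$,
define
\[
\Xi\psi(z,w)=\overline{\Phi(z,w)}^{\,2}(zw)^{M-1}\psi(z^M,w^M)
\quad\text{on }\T^2.
\]
If $\psi$ has degree less than $n$ in each variable, then all exponents in
$\Xi\psi$ lie between $1$ and $Mn-1$.

Set $N_0=1$ and $\cF_0=\{1\}$. Given a family $\cF_j$ of polynomials of degree
less than $N_j$ in each variable, put $b=MN_j$ and
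\[
T_1\psi(z,w)=w^{b-1}(\Xi\psi)(z,w^b),\qquad T_2\psi(z,w)=(T_1\psi)(w,z).
\]
We let $\cF_{j+1}=T_1\cF_j\cup T_2\cF_j$ and $N_{j+1}=b^2$. In $T_1\psi$, the
exponents of $z$ are less than $b$, and those of $w$ lie in $[b,b^2)$. Thus
$\cF_j$ consists of $2^j$ polynomials with disjoint spectra, and
$N_k=M^{2^{k+1}-2}\le\exp\exp(3k)$. We will show that \eqref{three} holds for
\begin{equation}\label{signs}
\psi=\sum_{\theta\in\cF_k}\pm\,\theta
\end{equation}
with a suitable choice of signs. By \eqref{indep}, each $\theta$ in $\cF_j$
satisfies $\|\theta\|_1=2^{-j}$ and $\|\theta\|_2^2=(\int u^2)^j$. In view of
\eqref{u2}, we have $\|\psi\|_2^2\ge(1-1/(2k))^k\ge1/2$ for every choice of
signs.

We next estimate the Hankel norm. For a nonnegative function $\omega$ on
$\N_0^2$, put $\|f\|_\omega^2=\sum_\alpha\omega(\alpha)|\widehat f(\alpha)|^2$.
We say that $\omega$ \emph{controls} $\psi$ if
$|\langle fg,\psi\rangle|\le\|f\|_\omega\|g\|_\omega$ for all analytic
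polynomials $f$ and $g$. Suppose that this is the case. Then:
\begin{itemize}
\item[(i)] If $\omega'$ controls $\psi'$, then $\omega+\omega'$ controls
$\psi+\psi'$.
\item[(ii)] If $\psi$ has degree less than $b$ in $z$, then
$\omega1_{\{\alpha_1<b\}}$ controls $\psi$.
\item[(iii)] The function
$\omega(\lfloor\alpha_1/M_1\rfloor,\lfloor\alpha_2/M_2\rfloor)$ controls
$z^{M_1-1}w^{M_2-1}\psi(z^{M_1},w^{M_2})$ for all positive integers $M_1,M_2$.
\end{itemize}
The first two statements are clear. For the third, write
$f=\sum z^rw^sf_{r,s}(z^{M_1},w^{M_2})$ with $0\le r<M_1$ and $0\le s<M_2$, and
likewise for $g$. The form in question equals
$\sum_{r,s}\langle f_{r,s}\,g_{M_1-1-r,M_2-1-s},\psi\rangle$, and we apply the
Cauchy--Schwarz inequality.

Let $[x_0,x_1,x_2]$ denote the function on $\N_0^2$ that equals $x_0$ at the
origin, $x_1$ at the other points of the two axes, and $x_2$ elsewhere. We claim
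that
\begin{equation}\label{claim}
\text{if $[1,6,12]$ controls $\psi$, then $\omega'=[1/2,\,11/2,\,12]$ controls
$\Xi\psi$.}
\end{equation}
By (iii), we have
$|\langle fg,\Xi\psi\rangle|\le\|\Phi f\|_\omega\|\Phi g\|_\omega$, where
$\omega=1$ if both $\alpha_i$ are less than $M$, $\omega=6$ if exactly one of
them is, and $\omega=12$ otherwise. It is thus enough to show that
$\|\Phi f\|_\omega\le\|f\|_{\omega'}$. Since $\Phi$ is homogeneous, we may
assume that $f$ is homogeneous, say of degree $n$. For $n=0$ the inequality
holds because $D<M$ and $\|\Phi\|_2^2=1/2$. For $n\ge1$, let
$f_0=c_1z^n+c_2w^n$ be the part of $f$ with spectrum on the axes. Then
$\|\Phi f_0\|_2^2=t\|f_0\|_2^2$ with
\[
t\le\tfrac12+|\widehat u(n)|\le\tfrac12+\tfrac1\pi<\tfrac56.
\]
Let $\Pi$ be the orthogonal projection onto the span of the monomials with
$\min(\alpha_1,\alpha_2)<M$, and note that $\Pi\Phi f_0=\Phi f_0$. Setting
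$X=\|\Pi\Phi f\|_2$ and $Y^2=\int(1-|\Phi|^2)|f|^2$, we get
\[
\|f_0\|_2^2=\langle\Pi\Phi f,\Phi f_0\rangle+\int(1-|\Phi|^2)f\overline{f_0}
\le\big(X\sqrt t+Y\sqrt{1-t}\big)\|f_0\|_2.
\]
It follows that
\[
\|f_0\|_2^2\le(6X^2+12Y^2)\Big(\frac t6+\frac{1-t}{12}\Big)
\le\frac{11}{72}(6X^2+12Y^2).
\]
As $72/11>13/2$, we conclude that
\[
\|\Phi f\|_\omega^2\le12\|\Phi f\|_2^2-6X^2=12\|f\|_2^2-(6X^2+12Y^2)
\le12\|f\|_2^2-\tfrac{13}2\|f_0\|_2^2=\|f\|_{\omega'}^2.
\]
This proves \eqref{claim}.

We can now show by induction that $[1,6,12]$ controls every signed sum over
$\cF_j$. This is clear for $j=0$. A signed sum over $\cF_{j+1}$ has the form
$T_1\psi+T_2\psi'$, where $\psi$ and $\psi'$ are signed sums over $\cF_j$. By
\eqref{claim}, (iii), and (ii), the function
\[
\omega_1(\alpha)=\omega'(\alpha_1,\lfloor\alpha_2/b\rfloor)\,1_{\{\alpha_1<b\}}
\]
controls $T_1\psi$, and $\omega_2(\alpha)=\omega_1(\alpha_2,\alpha_1)$ controls
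$T_2\psi'$. On the square $[0,b)^2$, we have $\omega_1+\omega_2=[1,6,11]$.
Outside this square, at most one of the two terms is nonzero, and that term is
$11/2$ on the axes and $12$ elsewhere. So $\omega_1+\omega_2\le[1,6,12]$, and
(i) completes the induction. Thus \eqref{signs} satisfies $\|H_\psi\|\le12$ for
every choice of signs.

It remains to estimate the $L^1$ norm. Define trigonometric polynomials
$\chi_j$ by $\chi_0=1$ and
\[
1-\chi_{j+1}(z,w)=\big(1-a(z,w^b)\big)\big(1-a(w,z^b)\big),\qquad
a(z,w)=u(z\overline w)\chi_j(z^M,w^M),
\]
where again $b=MN_j$. Since $|\Xi\theta|=u(z\overline w)|\theta(z^M,w^M)|$,
induction shows that $|\theta|\le\chi_j\le1$ for all $\theta$ in $\cF_j$. It
also shows that all exponents in $\chi_j$ have modulus less than $N_j$, because
those in $a$ then have modulus less than $b$. For the same reason,
$\int a(z,w^b)a(w,z^b)=(\int a)^2$. By \eqref{indep}, the numbers
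$q_j=\int\chi_j$ therefore satisfy $q_{j+1}=q_j-q_j^2/4$. Hence
$1/q_{j+1}\ge1/q_j+1/4$, and $q_k\le4/k$. The average of $\|\psi\|_1$ over all
signs in \eqref{signs} is at most
\[
\int\Big(\sum_{\theta\in\cF_k}|\theta|^2\Big)^{1/2}
\le\int\Big(\chi_k\sum_{\theta\in\cF_k}|\theta|\Big)^{1/2}
\le q_k^{1/2}\le\frac2{\sqrt k}.
\]
Some choice of signs thus gives \eqref{three}.
\end{proof}

\begin{proof}[Proof of the lower bounds and of the necessity of \textup{(c)}]
The polynomial in Lemma~\ref{example} satisfies
$\|\psi\|_*\ge\|\psi\|_2^2/\|\psi\|_1$ and $\|\psi\|_{1,w}\ge\|\psi\|_2^2$.
This gives the lower bounds in the corollary. Its Hankel form has rank at most
$N^d$. Taking $N=\lfloor e^p\rfloor$, we have $\|H_\psi\|_{S_p}\le e^d$ and
$\ell(N)\ge\log p$, and we obtain the lower bound in Theorem~\ref{sp}.

Taking instead $N=\lfloor(n/2)^{1/d}\rfloor$, we get for each $n\ge2$ a
polynomial $\psi_n$ such that
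\[
\|H_{\psi_n}\|\le1,\qquad\operatorname{rank}H_{\psi_n}\le n/2,\qquad
\|\psi_n\|_*\ge c_d\,\ell(n)^{m/2},
\]
with $c_d>0$ depending only on $d$.

Assume (b), and expand $f$ accordingly. The numbers $|H_{\psi_n}(g_j,h_j)|$ are
at most $1$, and their sum over $j$ is at most $n$. Since $(\lambda_j)$ and
$(\sigma_j)$ are nonincreasing,
\[
\sigma_n|\langle f,\psi_n\rangle|\le\sigma_n\sum_{j\le n}\lambda_j
\le\sum_j\sigma_j\lambda_j.
\]
By the uniform boundedness principle, $\sigma_n\|\psi_n\|_*$ is bounded, and
(c) follows.

Finally, assume that (a) holds and (c) fails. Choose $n_1\ge2$ and
$n_{j+1}\ge2n_j$ such that $\sigma_{n_j}\ell(n_j)^{m/2}\ge4^j$, and set
$n_0=0$. For $\varepsilon$ in the unit ball of $\ell^\infty$, put
\[
\psi^\varepsilon=\sum_{j\ge1}\varepsilon_j2^{-j}\sigma_{n_j}\psi_{n_j}.
\]
This series converges in $H^2(\D^d)$ because
$\|\psi_n\|_2\le\|H_{\psi_n}\|\le1$. If $n_{j-1}<n\le n_j$, then the first
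$j-1$ terms give a form of rank less than $n$, and the others give a form of
norm at most $\sigma_{n_j}\le\sigma_n$. Thus
$s_n(H_{\psi^\varepsilon})\le\sigma_n$ for all $n$. By (a) and the closed graph
theorem, $\varepsilon\mapsto\psi^\varepsilon$ is bounded from $\ell^\infty$ to
the Banach space $P_+L^\infty(\T^d)$ with norm $\|\cdot\|_*$. But the image of
the $j$th unit vector has norm at least $c_d2^j$, which is a contradiction.
\end{proof}

The same arguments give the sharp form of Carleson's counterexample in every
dimension. Let $W$ be a positive nonincreasing function on $[1,\infty)$. Then
the condition $\mu^*(Q)\le W(1/|Q|)$, imposed on rectangles alone, implies
\eqref{chang} for some $K$ if and only if $W=O(\ell^{-m})$. Sufficiency follows
from Lemma~\ref{endpoint}, since at most $(2x)^d$ rectangles have measure at
least $1/x$. For necessity, let $N$ be a power of $2$, take $\psi$ from
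Lemma~\ref{example}, and let $\nu_N$ be the restriction of $\mu_\psi$ to the
rectangles whose sides all have measure at least $1/N$. A computation with
monomials gives $|\nu_N|\ge4^{-d}\|\psi\|_2^2$. By Lemma~\ref{duality} with
$f=\psi$, the constant in \eqref{chang} for $\nu_N$ is at least
$(c\,\ell(N))^m$. On the other hand, $\nu_N^*\le C^d$ by Lemma~\ref{kernels},
and $\nu_N^*(Q)=0$ when $|Q|<N^{-d}$. If $W\ell^m$ is unbounded, then for a
suitable sequence $(N_j)$ the mass $C^{-d}\sum_{j\ge1}2^{-j}W(N_j^d)\nu_{N_j}$
satisfies the condition on rectangles but violates \eqref{chang} for every $K$.

\begin{thebibliography}{99}

\bibitem{Ba} K. Bampouras, \emph{Failure of Nehari's theorem for multiplicative
Hankel forms in Schatten classes II}, arXiv:2610.06728.

\bibitem{BaP} K. Bampouras and K.-M. Perfekt, \emph{Recovering product BMO from
Schatten Hankel operators}, arXiv:2604.26722.

\bibitem{BrP} O. F. Brevig and K.-M. Perfekt, \emph{Failure of Nehari's theorem
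for multiplicative Hankel forms in Schatten classes}, Studia Math. \textbf{228}
(2015), 101--108.

\bibitem{Ca} L. Carleson, \emph{A counter example for measures bounded on $H^p$
for the bi-disc}, Report No. 7, Institut Mittag-Leffler, 1974.

\bibitem{Ch} S.-Y. A. Chang, \emph{Carleson measure on the bi-disc}, Ann. of
Math. (2) \textbf{109} (1979), 613--620.

\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{A continuous version of
duality of $H^1$ with BMO on the bidisc}, Ann. of Math. (2) \textbf{112}
(1980), 179--201.

\bibitem{FL} S. H. Ferguson and M. T. Lacey, \emph{A characterization of
product BMO by commutators}, Acta Math. \textbf{189} (2002), 143--160.

\bibitem{FS} S. H. Ferguson and C. Sadosky, \emph{Characterizations of bounded
mean oscillation on the polydisk in terms of Hankel operators and Carleson
measures}, J. Anal. Math. \textbf{81} (2000), 239--267.

\bibitem{Ga} A. M. Garsia, \emph{Martingale Inequalities: Seminar Notes on
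Recent Progress}, W. A. Benjamin, Reading, MA, 1973.

\bibitem{GK} I. C. Gohberg and M. G. Kre\u{\i}n, \emph{Introduction to the
Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., Providence, RI,
1969.

\bibitem{H1} H. Helson, \emph{Hankel forms and sums of random variables},
Studia Math. \textbf{176} (2006), 85--92.

\bibitem{H2} H. Helson, \emph{Hankel forms}, Studia Math. \textbf{198} (2010),
79--84.

\bibitem{HTV} I. Holmes, S. Treil, and A. Volberg, \emph{Dyadic bi-parameter
repeated commutator and dyadic product BMO}, arXiv:2101.00763.

\bibitem{LT} M. T. Lacey and E. Terwilleger, \emph{Hankel operators in several
complex variables and product BMO}, Houston J. Math. \textbf{35} (2009),
159--183.

\bibitem{LW} C. Li and K. Wang, \emph{Besov spaces and product BMO over
polydisc}, arXiv:2610.10884.

\bibitem{MZ} J. Marcinkiewicz and A. Zygmund, \emph{A theorem of Lusin}, Duke
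Math. J. \textbf{4} (1938), 473--485.

\bibitem{Ne} Z. Nehari, \emph{On bounded bilinear forms}, Ann. of Math. (2)
\textbf{65} (1957), 153--162.

\bibitem{OS} J. Ortega-Cerd\`a and K. Seip, \emph{A lower bound in Nehari's
theorem on the polydisc}, J. Anal. Math. \textbf{118} (2012), 339--342.

\bibitem{Ta} T. Tao, \emph{Dyadic product $H^1$, BMO, and Carleson's
counterexample}, expository note.

\end{thebibliography}

\end{document}
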